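\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\Hil}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title{\bf Massive Quantum Field Theories\\ with Arbitrary Quantum Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every finitely generated unitary tensor category $\C$ we construct a local, Poincar\'e covariant net on two-dimensional Minkowski space, with a unique vacuum and a mass gap, whose superselection sectors form exactly the tensor category $\C$. In particular every pure finite dimensional weak $C^*$-Hopf algebra is the quantum symmetry of a relativistic theory. The algebras of double cones above a minimal size are type III factors with the vacuum as a cyclic vector. The main estimate also proves modular nuclearity at large distances for non-diagonal factorizing $S$-matrices, including those of the $O(N)$ sigma models.
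\end{abstract}

\section{Introduction}

In four dimensions the superselection sectors of a quantum field theory are the representations of a compact group, and every compact metrizable group occurs \cite{DP}. In two dimensions the statistical dimensions need not be integers. B\"ohm and Szlach\'anyi \cite{BSz} introduced weak $C^*$-Hopf algebras to replace the group. They attached one to every unitary solution of the pentagon equation, that is, to every unitary fusion category. So every rational theory has a quantum symmetry. Does every quantum symmetry have a theory?

On the lattice the answer is known. The quantum chains of \cite{NSz,BSz} and their categorical versions exist for every fusion category, and their sectors are described by its double \cite{CJ,HJJY}. In the continuum the question is usually asked for conformal theories \cite{J}. There it has been answered for particular families, for example twisted group doubles \cite{EG}; see \cite{Ar} for recent work on the Haagerup categories. To our knowledge no construction of a relativistic theory, conformal or not, has been available for a general fusion category.

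We give such a construction, with massive particles, and finiteness of the category turns out to be unnecessary. Let $\C$ be any unitary tensor category generated by finitely many objects. We obtain a local Poincar\'e covariant net $\A$ with a unique vacuum, a mass gap and wedge duality. Every simple object $q$ of $\C$ gives an irreducible positive energy representation $\pi_q$, which is equivalent to the vacuum representation outside any large double cone. There are no other sectors with this property. The composition of sectors is the tensor product of $\C$, including its $6j$-symbols, and the index of $\pi_q$ is $d_q^2$. The precise statement is Theorem \ref{main}.

The result has two limitations. First, we control the local algebras only for double cones wider than some $s_0$ Compton wavelengths. A restriction of this kind is also present for the integrable models of \cite{AL}. Second, the theories are massive, so the conformal question remains open. Haag duality holds for wedges, but it cannot be expected for double cones, since it would make $\C$ braided (compare \cite{M}).

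The starting point is the construction of wedge algebras from a factorizing $S$-matrix due to Schroer and Lechner \cite{S,BL,L,LS}. We carry it out inside $\C$ (Sects.\,2 and 3). The $S$-matrix we use is of Temperley--Lieb type. Such solutions are old \cite{Z,HST}, and their relation to categorical symmetry is discussed in \cite{CCK}. The resulting wedge algebras are close to the twisted Araki--Woods algebras of \cite{CL,KW}, and Sect.\,3 adapts known arguments.

The real problem is to show that the intersection of two opposite wedge algebras is large. In Lechner's approach this follows from the modular nuclearity condition of \cite{BDL}. That condition was established at large distances for classes of scalar and diagonal $S$-matrices, while in the non-diagonal case it was reduced to a conjecture on certain intertwiners \cite{AL}. Our $S$-matrices are not diagonal, and Sect.\,4 gives an estimate which needs no such intertwiners. It continues only one rapidity at a time, and then bounds the number of states by the number of bosonic states.

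Nuclearity alone does not produce local operators that are invariant under the symmetry, and for infinite $\C$ there is no normalized Haar measure to average with. In Sect.\,5 we therefore prove a split property within the category: the Fock object $F$ is isomorphic to $F\ot F$, in such a way that a left wedge acts on the first factor and a distant right wedge on the second. The local algebras and the classification of sectors are read off from this isomorphism in Sect.\,6.

\section{Axioms of Factorizing $S$-Matrices}

Throughout, $\C$ is a unitary tensor category: a strict rigid $C^*$-tensor category with simple unit $\one$, direct sums and subobjects. Let $I\ni\one$ be a set of representatives of its simple objects. Tensor products of objects are written by juxtaposition. We use standard solutions $r_c\colon\one\to c\bar c$ and $\bar r_c\colon\one\to\bar cc$ of the conjugate equations, so that $r_c^*r_c=d_c$, and we write $\tr$ for the associated spherical trace.

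We enlarge $\C$ by admitting objects $G=\bigoplus_{q\in I}G_q\ot q$ with separable Hilbert spaces $G_q$. Morphisms are uniformly bounded families of operators. Thus $\Hom(\one,G)$ is a Hilbert space, and a morphism $G\to G'$ is the same as a bounded family of operators $\Hom(\one,Gb)\to\Hom(\one,G'b)$, $b\in I$. Identity morphisms of outer tensor factors are often omitted.

We assume that $\C$ is generated by one object $X_0$, which we may take with $d_{X_0}>1$. Then $X=X_0\oplus\bar X_0$ has dimension $d>2$ and the following two properties. Every simple object is contained in a power of $X$, and there is a morphism $r\colon\one\to XX$ such that $(r,r)$ is a standard solution. From Sect.\,3 on, only these two properties and the following axioms are used.

\begin{defi}
An $S$-matrix on $X$ is a function $S$ with values in $\End(XX)$ such that
\begin{gather}
S\text{ is bounded and analytic on }-\kappa<\mathrm{Im}\,\theta<\pi+\kappa\text{ for some }\kappa>0,\tag{A.1}\\
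S(\theta)^*=S(\theta)^{-1}=S(-\theta),\tag{A.2}\\
S_1(\theta)S_2(\theta+\theta')S_1(\theta')=S_2(\theta')S_1(\theta+\theta')S_2(\theta),\tag{A.3}\\
(S(\theta)\ot1)(1\ot r)=(1\ot S(i\pi-\theta))(r\ot1)\tag{A.4}
\end{gather}
for all real $\theta,\theta'$. Here $S_j$ acts on the tensor factors $j$ and $j+1$.
\end{defi}

\begin{prop}
If $d>2$, then $X$ admits an $S$-matrix.
\end{prop}

\begin{proof}
Write $d=2\cosh\mu$ with $\mu>0$, and put $e=rr^*$ and $u=\mu\theta/(i\pi)$. Define
\[
S(\theta)=\varrho(u)\bigl(\sinh(\mu-u)\,1+\sinh(u)\,e\bigr),\qquad
\varrho(u)=2\exp\Bigl(-\mu+\sum_{j\ge1}\frac{\exp(-2j\mu)}{j}\,\frac{\cosh j(\mu-2u)}{\cosh j\mu}\Bigr).
\]
The series converges uniformly for $-\mu/2\le\mathrm{Re}\,u\le3\mu/2$, which gives (A.1). The morphisms $e_j$ satisfy the Temperley--Lieb relations with parameter $d$, and the bracket is Baxter's solution of (A.3). The substitution $\theta\mapsto i\pi-\theta$ is $u\mapsto\mu-u$. It fixes $\varrho$ and exchanges the two coefficients, so (A.4) follows from $(e\ot1)(1\ot r)=r\ot1$ and $(1\ot e)(r\ot1)=1\ot r$.

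For real $\theta$ we have $u=iy$ with $y$ real, so $S(\theta)^*=S(-\theta)$. The eigenvalues of the bracket are $\sinh(\mu\pm iy)$, and
\[
\log|\sinh(\mu\pm iy)|=\mu-\log2-\sum_{j\ge1}\frac{\exp(-2j\mu)}{j}\cos2jy=-\log|\varrho(iy)| .
\]
Hence $S(\theta)$ is unitary.
\end{proof}

The axioms are preserved when the order of tensor products is reversed. So every statement below has a mirror image, in which left and right are exchanged and rapidities change sign.

\section{The Wedge Algebras}

We take the particle mass to be $1$. By (A.2) and (A.3) the operators
\begin{equation}\label{D}
(D_j\Psi)(\theta_1,\dots,\theta_n)=S_j(\theta_{j+1}-\theta_j)\,\Psi(\theta_1,\dots,\theta_{j+1},\theta_j,\dots,\theta_n)
\end{equation}
generate a unitary representation $D$ of the symmetric group on $L^2(\R^n)\ot X^n$. Let $P_n$ be the projection onto the invariant subobject $F_n$. Restriction to $\theta_1<\dots<\theta_n$ shows that $F_n$ is an infinite multiple of $X^n$ for $n\ge1$. The Fock object is $F=\bigoplus_{n\ge0}F_n$, and $\Omega\colon\one\to F$ is the inclusion of $F_0$. Put
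\[
k_j=-i\,\partial/\partial\theta_j,\qquad B=\sum_jk_j,\qquad H=\sum_j\cosh\theta_j,\qquad
U(x)=\exp i\Bigl(x^0H-x^1\sum_j\sinh\theta_j\Bigr).
\]
The translations $U(x)$ and the boosts $e^{-itB}$ form a positive energy representation of the Poincar\'e group in $\End F$. We write $U(s)$ for the translation by $(0,s)$, and $W_R=\{x^1>|x^0|\}=-W_L$.

Recall that the domain of $e^{yk}$ is the Hardy space of a strip, with $(e^{yk}f)(\theta)=f(\theta-iy)$. In particular,
\begin{equation}\label{damp}
e^{\pi B/2}U(s)\supset e^{-sH}e^{\pi B/2}\qquad(s\ge0).
\end{equation}
The real subspaces $K_L=\{f:e^{-\pi k}f=\bar f\}$ and $K_R=\{g:e^{\pi k}g=\bar g\}$ of $L^2(\R)$ have dense complex spans. They are invariant under boosts, and under translations in $\overline{W_L}$ and $\overline{W_R}$ respectively.

Define creation operators $z_L^\dagger(f)\colon XF_n\to F_{n+1}$ and $z_R^\dagger(g)\colon F_nX\to F_{n+1}$ by
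\[
z_L^\dagger(f)\Psi=\sqrt{n+1}\,P_{n+1}(f\ot\Psi),\qquad z_R^\dagger(g)\Psi=\sqrt{n+1}\,P_{n+1}(\Psi\ot g).
\]
Their adjoints on $F_n$ are $z_L(f)=\sqrt n\,\langle f|_1$ and $z_R(g)=\sqrt n\,\langle g|_n$, where $\langle f|_j$ denotes integration against $\overline{f(\theta_j)}$. For $f\in K_L$ and $g\in K_R$ the fields are
\begin{align*}
\phi_L(f)&=(1_X\ot z_L^\dagger(f))(r\ot1)+z_L(f)\colon F\to XF,\\
\phi_R(g)&=(z_R^\dagger(g)\ot1_X)(1\ot r)+z_R(g)\colon F\to FX.
\end{align*}
They are bounded by $\mathrm{const}\cdot\sqrt{n+1}$ on $F_n$. Identities involving them are understood between components of fixed particle number.

\begin{lem}\label{comm}
$(\phi_L(f)\ot1_X)\phi_R(g)=(1_X\ot\phi_R(g))\phi_L(f)$.
\end{lem}

\begin{proof}
The terms with two creators agree, and so do those with two annihilators. In the mixed terms use
\[
(n+1)P_{n+1}(\Psi\ot g)=\sum_{j=1}^{n+1}D_j\cdots D_n(\Psi\ot g)
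\]
and its mirror image. All summands cancel except those in which the new particle crosses all the others. Thus on $F_n$ the difference of the two sides is multiplication by
\begin{equation}\label{diff}
\int\bar f(\theta)g(\theta)G(\theta)\,d\theta-\int f(\theta)\bar g(\theta)G'(\theta)\,d\theta,
\end{equation}
where
\begin{align*}
G(\theta)&=S_1(\theta_1-\theta)\cdots S_n(\theta_n-\theta)(1_{X^n}\ot r),\\
G'(\theta)&=S_{n+1}(\theta-\theta_n)\cdots S_2(\theta-\theta_1)(r\ot1_{X^n}).
\end{align*}
Applying (A.4) $n$ times gives $G(\theta)=G'(\theta+i\pi)$. The functions $f$ and $\bar g$ lie in the Hardy space of $0<\mathrm{Im}\,\theta<\pi$, with upper boundary values $\bar f$ and $g$. Since $G'$ is bounded and analytic there, \eqref{diff} vanishes by Cauchy's theorem.
\end{proof}

To obtain operators we attach labels on both sides:
\[
\Hil(a,b)=\Hom(\one,aFb),\qquad\Hil=\bigoplus_{a,b\in I}\Hil(a,b).
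\]
Let $p_a$ and $p'_b$ be the projections onto a given left and right label. The vectors without particles are spanned by $\Omega_a=(1\ot\Omega\ot1)r_a\in\Hil(a,\bar a)$, and $\|\Omega_a\|^2=d_a$.

For $t\in\Hom(aX,a')$ put $\Phi_L(t,f)=(t\ot1)(1_a\ot\phi_L(f))$. Its formal adjoint is $\Phi_L(t^\sharp,f)$, where $t^\sharp=(1\ot r^*)(t^*\ot1)$. Extend this to finite sums of such $t$. For $t=t^\sharp$ the vectors of finite particle number are entire analytic for $\Phi_L(t,f)$, so its closure is self-adjoint. Let $M_L$ be the von Neumann algebra generated by these operators and the $p_a$. Define $\Phi_R$ and $M_R$ in the mirror way. By Lemma \ref{comm} and the same analyticity, $M_L$ and $M_R$ commute.

Choose $\lambda_a>0$ such that $\Theta=\sum_a\lambda_a\Omega_a$ converges. Let $\Lambda$ be the operator equal to $\lambda_{a'}/\lambda_a$ on $\Hil(a',\bar a)$.

\begin{prop}\label{BWprop}
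$M_L$ is a type III factor and $M_L'=M_R$. The vector $\Theta$ is cyclic and separating for $M_L$, with modular operator given by $\Delta^{1/2}=\Lambda e^{-\pi B}$. The modular conjugation $J$ fixes every $\Omega_a$.
\end{prop}

\begin{proof}
The creation part of $\Phi_L(t,f)$ involves $u_t=(t\ot1)(1\ot r)$, which runs through $\Hom(a,a'X)$. By induction, polynomials of degree at most $n$ in the left fields, applied to the $\Omega_a$, give a dense set of vectors with at most $n$ particles. The same holds on the right. So $\Theta$ is cyclic and separating for both algebras.

Approximating right fields by difference quotients of their unitary groups, we also see that $M_R\Theta$ is a core for every self-adjoint left field. Hence:
\begin{itemize}
\item[$(*)$] A self-adjoint operator affiliated with $M_R'$ which agrees with a self-adjoint left field on $\Theta$ is equal to that field. The mirror statement holds as well.
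\end{itemize}

Let $\Sigma$ be the Tomita operator of $M_L$. Since $p_a\Theta=p'_{\bar a}\Theta$, both $\Sigma$ and $\Sigma^*$ fix $\Omega_a$. So $\Delta$ commutes with $p_a$, and $Jp_aJ=p'_{\bar a}$.

Next, $\Phi_L(t,f)\Omega_a=f\ot v(t)$ with $v(t)=(u_t\ot1)r_a$. We have $\|v(t)\|^2=\tr(t^*t)$ and $u_{t^\sharp}=t^*$. Therefore $\jmath\,v(t)=v(t^\sharp)$ defines an antiunitary involution of $\bigoplus_{a,b}\Hom(\one,aXb)$. Define $v'(t')$ and $\jmath'$ in the same way from the right. Both $\langle\jmath\,v(t),v'(t')\rangle$ and $\langle\jmath'v'(t'),v(t)\rangle$ equal $r_{a'}^*(t\ot t')(1\ot r\ot1)r_a$, so $\jmath'=\jmath$.

Put $J_1(f\ot v)=\bar f\ot\jmath\,v$. Applying left and right fields to $\Theta$ now gives
\[
\Sigma\supset J_1\Lambda e^{-\pi k},\qquad\Sigma^*\supset J_1\Lambda^{-1}e^{\pi k}.
\]
The right hand sides are adjoint operators on the one-particle space. So this space reduces $J$ and $\Delta$, and on it $J=J_1$ and $\Delta^{1/2}=\Lambda e^{-\pi k}$.

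By $(*)$, the unitaries $\Delta^{i\tau}$ and $(\Lambda e^{-\pi B})^{2i\tau}$ act in the same way on all left fields. They also commute with the $p_a$ and fix $\Theta$, so they are equal. Again by $(*)$, $J\Phi_L(t,f)J$ is a right field with wave function $\bar f$. Thus $M_L'=JM_LJ\subset M_R$.

Boost invariant vectors contain no particles. A central element of $M_L$ commutes with $\Delta$ and $\Lambda$, so it is a combination of the $p_a$. As it commutes with the fields and $X$ generates $\C$, it is a scalar. In the same way, the state defined by $\Omega$ on $p_\one M_Lp_\one$ has trivial centralizer. A von Neumann algebra other than $\mathbb C$ which has a faithful normal state with trivial centralizer is a type III factor.
\end{proof}

We now return to the category. For objects $a,a'$ of $\C$ let $\N_L(a,a')$ be the set of $w\in\Hom(aF,a'F)$ such that
\[
(w\ot1_X)(1_a\ot\phi_R(g))=(1_{a'}\ot\phi_R(g))\,w\qquad(g\in K_R).
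\]
Define $\N_R(b,b')\subset\Hom(Fb,Fb')$ in the mirror way. An upper index $u$ denotes the translate by $U(u)$. We abbreviate $N_L^u=\N_L^u(\one,\one)$ and $N_R^u=\N_R^u(\one,\one)$.

Operators on $\Hil$ commuting with all $p'_b$ are matrices of morphisms $aF\to a'F$. So for simple labels $\N_L(a,a')=p_{a'}M_R'p_a=p_{a'}M_Lp_a$. We shall use the following properties and their mirror images.

\begin{itemize}
\item[(N1)] $\N_L$ contains the morphisms of $\C$ and is closed under products, adjoints and $w\mapsto1_c\ot w$. In particular Frobenius reciprocity can be applied to its labels.
\item[(N2)] $\N_L$ and $\N_R$ commute, in the sense that $(w\ot1_{b'})(1_a\ot y)=(1_{a'}\ot y)(w\ot1_b)$. Each consists of all morphisms commuting with the other.
\item[(N3)] $\N_L(a,\one)$ contains a unitary for every $a\ne0$.
\item[(N4)] For simple labels, $w\in\N_L(a,a')$ and $y\in\N_R(b,b')$, we have
\[
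e^{-\pi B}w\Omega_a=Jw^*\Omega_{a'},\qquad e^{\pi B}y\Omega_{\bar b}=Jy^*\Omega_{\bar b'},\qquad Jy^*J\in\N_L(\bar b',\bar b).
\]
\item[(N5)] The spaces $\N_L^u(a,a')$ increase with $u$, and their union is $\sigma$-weakly dense in $\Hom(aF,a'F)$.
\end{itemize}

All of this is immediate from the definitions and Proposition \ref{BWprop}, except the density in (N5). For that, let $y\in\N_R^u(b,b')$ for all $u>0$, with $b,b'$ simple. By \eqref{damp} and (N4), $e^{\pi B/2}y\Omega_{\bar b}=e^{-uH}\chi_u$ with $\|\chi_u\|$ bounded. Letting $u\to\infty$ shows that $y\Omega_{\bar b}$ contains no particles. So the intersection of the translates of $M_R$ is generated by the $p'_b$. Now take commutants.

\section{The Phase Space Estimate}

We write $\Psi_n$ for the $n$-particle component of a vector $\Psi$.

\begin{thm}\label{est}
There is a constant $C$ with the following property. For all $n\ge1$ and $b\in I$ there are orthonormal $n$-particle vectors $\zeta_i\in\Hil(\one,b)$ and numbers $\varepsilon_i\ge0$ with
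\[
\sum_i\varepsilon_i\le C^n\dim\Hom(\one,X^nb),
\]
such that for every $y\in\N_R(\one,b)$ the vector $\eta=e^{-2H}e^{\pi B/2}(y\Omega)_n$ lies in the closed span of the $\zeta_i$ and satisfies $|\langle\zeta_i,\eta\rangle|\le\varepsilon_i\|y\|$.
\end{thm}

\begin{proof}
Put $E=\Hom(\one,X^nb)$, so that the vectors in question lie in $L^2(\R^n)\ot E$. We may assume $E\neq0$, whence $d_b\le d^n$. Let $\|y\|\le1$. Fix $0<\delta<\min(\kappa,\pi/2)$, and let $\sigma\ge1$ bound $\|S\|$ on $|\mathrm{Im}\,\theta|\le\delta$. The constants $C_0,C_1$ below are independent of $n$, $b$ and $y$.

\medskip\noindent
{\em Step 1: the first and the last rapidity.} Put
\[
\psi=(y\Omega)_n,\qquad\xi=e^{\pi B/2}\psi,\qquad\psi'=e^{\pi B}\psi.
\]
By (N4), $\psi'=(w\Omega_{\bar b})_n$ for some $w\in\N_L(\bar b,\one)$ with $\|w\|\le1$. Thus $\|\psi\|\le1$, $\|\psi'\|\le d_b^{1/2}$ and $\|\xi\|\le d_b^{1/4}$.

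Let $h\in L^2(\R)$ have compactly supported Fourier transform. Write $\bar h=f_1+if_2$ with $f_1,f_2\in K_L$. Then $f_1-if_2=e^{\pi k}h$. So $y$ commutes with
\[
\phi_L(f_1)+i\phi_L(f_2)=(1\ot z_L^\dagger(\bar h))(r\ot1)+z_L(e^{\pi k}h).
\]
Apply this relation to $\Omega$ and take the component with $n-1$ particles. The term containing $z_L$ is $\sqrt n\,\langle e^{\pi k}h|_1\psi$. The two terms containing $z_L^\dagger$ have norms at most $\sqrt d\,\|h\|$ and $\sqrt{(n-1)d}\,\|h\|$. Together with the mirror argument for $w\Omega_{\bar b}$, this gives
\begin{equation}\label{cross}
\|\langle e^{\pi k}h|_1\psi\|\le2\sqrt d\,\|h\|,\qquad\|\langle e^{-\pi k}h|_n\psi'\|\le2\sqrt{dd_b}\,\|h\|.
\end{equation}

Let $B'=k_2+\dots+k_n$ and $\chi=\langle e^{\pi k}h|_1\psi$. Then $e^{\pi B'}\chi=\langle h|_1\psi'$ and $e^{\pi B'/2}\chi=\langle e^{\pi k/2}h|_1\xi$. By the Schwarz inequality and \eqref{cross},
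\[
\|\langle e^{\pi k/2}h|_1\xi\|^2\le\|\chi\|\,\|e^{\pi B'}\chi\|\le2\sqrt{dd_b}\,\|h\|^2 .
\]
Regard $\xi$ as a Hilbert--Schmidt operator with values in $L^2(\R,d\theta_1)$. The last inequality shows that $\xi=(1+e^{\pi k/2})^{-1}Z$, where $Z$ has {\em operator} norm at most $3(dd_b)^{1/4}$.

Let $\gamma(\theta)=e^{-2\cosh\theta}$. The operator
\[
e^{\delta k}\,\gamma(\theta)\,(1+e^{\pi k/2})^{-1}=\gamma(\theta-i\delta)\cdot e^{\delta k}(1+e^{\pi k/2})^{-1}
\]
is the product of a square integrable function of $\theta$ and one of $k$, so it is Hilbert--Schmidt. This bounds the $L^2$ norm of $e^{\delta k_1}\gamma(\theta_1)\xi$. The other factors $\gamma(\theta_j)$ of $e^{-2H}$ are contractions commuting with $k_1$. The second inequality in \eqref{cross} is used in the same way, with the roles of $\psi$ and $\psi'$ exchanged. We obtain
\begin{equation}\label{ends}
\|e^{\delta k_1}\eta\|\le C_0d^{n/4},\qquad\|e^{-\delta k_n}\eta\|\le C_0d^{n/4}.
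\end{equation}

\noindent
{\em Step 2: the other rapidities.} Since $\eta=D_{j-1}\cdots D_1\eta$, we have
\[
\eta(\theta_1,\dots,\theta_n)=S_{j-1}(\theta_j-\theta_{j-1})\cdots S_1(\theta_j-\theta_1)\,\eta(\theta_j,\theta_1,\dots,\theta_{j-1},\theta_{j+1},\dots,\theta_n).
\]
The prefactor is analytic in $\theta_j$ and bounded by $\sigma^n$ for $|\mathrm{Im}\,\theta_j|\le\delta$. Hence $\|e^{\delta k_j}\eta\|\le\sigma^n\|e^{\delta k_1}\eta\|$. Moving $\theta_j$ to the last place gives $\|e^{-\delta k_j}\eta\|\le\sigma^n\|e^{-\delta k_n}\eta\|$.

Put $K=\frac\delta n\sum_j|k_j|$. By convexity $e^{2K}\le\frac1n\sum_je^{2\delta|k_j|}$. So \eqref{ends} yields
\begin{equation}\label{star}
\|\eta\|_*:=\bigl(\|e^{2H}\eta\|^2+\|e^K\eta\|^2\bigr)^{1/2}\le C_1^n .
\end{equation}

\noindent
{\em Step 3: counting states.} Let $\mathcal K$ be the Hilbert space of vectors in the range of $P_n$ with finite norm $\|\cdot\|_*$. Let $L=H+K/2$, defined as a form sum. It is the sum of $n$ copies of the one-particle operator $\ell=\cosh\theta+\frac\delta{2n}|k|\ge1$. By the Golden--Thompson inequality,
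\[
\Tr e^{-\ell}\le\frac1{2\pi}\int e^{-\cosh\theta}d\theta\int e^{-\delta|k|/2n}dk\le\frac n\delta .
\]
In particular $L$ has compact resolvent, so the inclusion of $\mathcal K$ into $L^2(\R^n)\ot E$ is compact.

Let $s_i$ be the singular values of this inclusion. There are vectors $\zeta_i\in\mathcal K$, orthonormal in $L^2$, such that the $s_i\zeta_i$ form an orthonormal basis of $\mathcal K$. Thus $|\langle\zeta_i,\eta\rangle|\le s_i\|\eta\|_*$ for $\eta\in\mathcal K$. By Jensen's inequality, the expectations of $2H$ and of $K$ in $\zeta_i$ are at most $\log\|\zeta_i\|_*=-\log s_i$. So the expectation of $L$ is at most $-\log s_i$. Using Jensen's inequality once more,
\[
\sum_is_i\le\sum_i\langle\zeta_i,e^{-L}\zeta_i\rangle\le\Tr(P_ne^{-L})=\frac1{n!}\sum_\nu\Tr(D(\nu)e^{-L}),
\]
where $\nu$ runs through the permutations.

By \eqref{D}, $D(\nu)$ is the ordinary permutation $V_\nu$ of the variables, followed by multiplication with a function whose values are unitaries on $E$. The operator $e^{-L/2}$ is Hilbert--Schmidt. Its kernel is non-negative, by the Trotter formula and the positivity of the Poisson kernel. Writing the trace as an integral of kernels, we get
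\[
|\Tr(D(\nu)e^{-L})|\le\dim E\cdot\Tr_{L^2(\R^n)}(V_\nu e^{-L}).
\]
The average of the last trace over $\nu$ is the trace of the $n$-th symmetric power of $e^{-\ell}$. If $\tau_m\le1/e$ are the eigenvalues of $e^{-\ell}$, this is at most
\[
\prod_m(1-\tau_m)^{-1}\le\exp(2\Tr e^{-\ell})\le e^{2n/\delta}.
\]
So $\sum_is_i\le e^{2n/\delta}\dim E$. By \eqref{star} we may take $\varepsilon_i=C_1^ns_i$.
\end{proof}

From now on we take $C\geq1$ and put $s_0=2+\log(Cd)$.

\section{The Splitting Morphism}

On the object $FF$, left wedge morphisms act on the first factor and right wedge morphisms on the second. Let $\T(u,v)\subset\End(FF)$ be the von Neumann algebra of all endomorphisms commuting with $\N_L^u\ot1$ and with $1\ot\N_R^v$. It contains the {\em transporters}
\begin{equation}\label{transp}
z=(y\ot1)(1\ot w)\colon FF\to FcF\to FF,\qquad y\in\N_R^u(c,\one),\quad w\in\N_L^v(\one,c).
\end{equation}
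Algebras of this kind appear in the work of Longo and Rehren \cite{LR} and of Popa \cite{P}.

\begin{lem}\label{Tlem}
For all real $u,v$, the algebra $\T(u,v)$ is a type III factor and is generated by the transporters.
\end{lem}

\begin{proof}
Conjugating by $U(u)\ot U(v)$, we may assume $u=v=0$, and we write $\T=\T(0,0)$. The product of two transporters is the transporter built from $y(y'\ot1_c)$ and $(1_{c'}\ot w)w'$. The adjoint of \eqref{transp} is the transporter built from $(1\ot r_c^*)(y^*\ot1_{\bar c})$ and $(1_{\bar c}\ot w^*)(\bar r_c\ot1)$. So the transporters span a unital $*$-algebra $\T_0$, and simple $c$ suffice to span it.

Let $\T$ act on $\Hom(\one,FF)$, and put $\Omega_2=\Omega\ot\Omega$. By cyclicity of $\Theta$, the ranges of the morphisms
\[
(w\ot y)(1_a\ot\Omega_2\ot1_b),\qquad w\in\N_L(a,\one),\quad y\in\N_R(b,\one),
\]
span $FF$. An element of $\T$ which annihilates $\Omega_2$ annihilates all of them. So the action is faithful and $\Omega_2$ is separating.

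Frobenius reciprocity identifies $\Hom(\one,FF)$ unitarily with each of the spaces
\[
\bigoplus_{c\in I}\Hil(\bar c,\one)\ot\Hil(c,\one),\qquad\bigoplus_{c\in I}\Hil(\one,c)\ot\Hil(\one,\bar c).
\]
For a transporter $z$ with simple $c$, the first identification sends $z\Omega_2$ to $d_c^{-1/2}\,y\Omega_{\bar c}\ot w\Omega$. The second sends $z^*\Omega_2$ to $d_c^{-1/2}\,y^*\Omega\ot w^*\Omega_c$. Hence $\T_0\Omega_2$ is dense. With $\tilde B=B\ot1-1\ot B$, property (N4) gives
\[
\|z^*\Omega_2\|=\|e^{\pi\tilde B}z\Omega_2\|\qquad(z\in\T_0).
\]
The space $\T_0\Omega_2$ is invariant under $e^{it\tilde B}$, so it is a core for $e^{\pi\tilde B}$. Therefore $e^{2\pi\tilde B}$ is the modular operator of $\T_0''$.

The group $e^{it\tilde B}$ also normalizes $\T$. Thus the subalgebra $\T'\subset\T_0'$ is invariant under the modular group of $\T_0'$ and has $\Omega_2$ as a cyclic vector. By Takesaki's theorem \cite{T} it equals $\T_0'$, so $\T=\T_0''$. Finally, the only vectors fixed by $e^{it\tilde B}$ are the multiples of $\Omega_2$. So the centralizer is trivial and $\T$ is a type III factor.
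\end{proof}

\begin{thm}\label{split}
For $s>s_0$ there is a unitary $Y\colon F\to FF$ such that
\[
(1_{a'}\ot Y)\,w=(w\ot1_F)(1_a\ot Y),\qquad(Y\ot1_{b'})\,y=(1_F\ot y)(Y\ot1_b)
\]
for all $w\in\N_L(a,a')$ and $y\in\N_R^s(b,b')$.
\end{thm}

\begin{proof}
Put $G_1=F$ and $G_2=FF$. For such $w$ and $y$ define $[w,y]_m\colon aG_mb\to a'G_mb'$ by
\[
[w,y]_1=(w\ot1_{b'})(1_a\ot y),\qquad[w,y]_2=w\ot y .
\]
By (N2), both brackets respect products and adjoints. For $w\in\N_L(c,\one)$ and $y\in\N_R^s(\bar c,\one)$ define an operator on $\Hom(\one,G_m)$ by
\[
T_m(w,y)\Psi=[w,y]_m(1_c\ot\Psi\ot1_{\bar c})\,r_c .
\]
Standard solutions are multiplicative and spherical. This gives, for both values of $m$,
\begin{equation}\label{rules}
\begin{split}
T_m(w,y)\,T_m(w',y')&=T_m\bigl(w(1_c\ot w'),\,y(y'\ot1_{\bar c})\bigr),\\
T_m(w,y)^*&=T_m\bigl((\bar r_c^*\ot1)(1_{\bar c}\ot w^*),\,(1\ot\bar r_c^*)(y^*\ot1_c)\bigr).
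\end{split}
\end{equation}
So these operators span a unital $*$-algebra $\mathcal S_m$. As standard solutions are additive, simple $c$ suffice to span it.

\medskip\noindent
{\em Step 1: expansion of the vacuum state.} Let $c$ be simple, and write $y=U(s)y_0U(s)^*$. By \eqref{damp},
\[
\langle\Omega,T_1(w,y)\Omega\rangle=\langle U(s)y_0^*\Omega,\,w\Omega_c\rangle
=\bigl\langle e^{-2H}e^{\pi B/2}y_0^*\Omega,\ e^{-(s-2)H}e^{-\pi B/2}w\Omega_c\bigr\rangle .
\]
By (N4), $\|e^{-\pi B/2}w\Omega_c\|\le d_c^{1/2}\|w\|$, and $H\ge n$ on $F_n$. Insert the vectors $\zeta_i$ of Theorem \ref{est}, with $b=\bar c$, in each $n$-particle component. The component $n=0$ occurs only for $c=\one$ and is one-dimensional. We obtain
\begin{equation}\label{series}
\langle\Omega,T_1(w,y)\Omega\rangle=\sum_lf_{c,l}(w)\,g_{c,l}(y),
\end{equation}
with linear functionals satisfying
\[
\sum_l\|f_{c,l}\|\,\|g_{c,l}\|\le d_c^{1/2}\sum_{n\ge0}C^ne^{-(s-2)n}\dim\Hom(c,X^n).
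\]
These functionals are normal. Indeed, the maps $w\mapsto e^{-\pi B/2}w\Omega_c$ and $y_0\mapsto e^{\pi B/2}y_0^*\Omega$ are bounded, and their scalar products with a dense set of vectors are weakly continuous.

\medskip\noindent
{\em Step 2: each term is a vector functional of $\mathcal S_2$.} Let $f,g$ be one of the pairs in \eqref{series}. A type III factor on a separable Hilbert space is in standard form. So $f(w)=\langle\xi',w\xi\rangle$ and $g(y)=\langle\chi',y\chi\rangle$, where
\[
\xi\in\Hil(c,\one),\quad\chi\in\Hil(\one,\bar c),\quad\xi',\chi'\in\Hil(\one,\one),\quad
\|\xi\|\|\xi'\|=\|f\|,\quad\|\chi\|\|\chi'\|=\|g\|.
\]
Write $\xi=(1_c\ot\alpha)r_c$ and $\chi=(\beta\ot1_{\bar c})r_c$, with $\alpha\colon\bar c\to F$ and $\beta\colon c\to F$. Put $\Psi=(\alpha\ot\beta)\bar r_c$, so that $\|\Psi\|=d_c^{-1/2}\|\xi\|\|\chi\|$.

Now let $c'\in I$ and $w\in\N_L(c',\one)$. The morphism $\xi'^*w(1_{c'}\ot\alpha)\colon c'\bar c\to\one$ vanishes unless $c'=c$, and then it equals $f(w)r_c^*/d_c$. The mirror statement holds for $y\in\N_R^s(\bar c',\one)$. Hence
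\[
d_c\,\langle\xi'\ot\chi',\,T_2(w,y)\Psi\rangle=\delta_{cc'}f(w)g(y).
\]
The functional on the left has norm at most $d_c^{1/2}\|f\|\|g\|$.

Sum these functionals over $c$ and $l$. Since $\sum_cd_c\dim\Hom(c,X^n)=d^n$, the sum of their norms is at most $\sum_n(Cd\,e^{2-s})^n<\infty$. So there is a normal functional $\omega$ on $\mathcal S_2''$ with
\[
\omega(T_2(w,y))=\langle\Omega,T_1(w,y)\Omega\rangle .
\]

\noindent
{\em Step 3: construction of $Y$.} By \eqref{rules}, $\omega$ is positive on $\mathcal S_2$, so it is a normal state of $\mathcal S_2''$. The commutant of $\mathcal S_2$ contains the type III factor $\T(0,s)$ and is therefore properly infinite. So $\omega$ is the vector state of some $\Omega'\in\Hom(\one,FF)$. We claim that
\begin{equation}\label{same}
(1_{a'}\ot\Omega^*\ot1_{b'})[w,y]_1(1_a\ot\Omega\ot1_b)=(1_{a'}\ot\Omega'^*\ot1_{b'})[w,y]_2(1_a\ot\Omega'\ot1_b)
\end{equation}
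for all labels. By (N1) we may assume that $a'=b'=\one$ and that $a,b$ are simple. Then both sides vanish unless $b=\bar a$. In that case they are determined by their products with $r_a$, and these agree by the choice of $\Omega'$.

For $w\in\N_L(a,\one)$ and $y\in\N_R^s(b,\one)$ put
\[
Y_0\,[w,y]_1(1_a\ot\Omega\ot1_b)=[w,y]_2(1_a\ot\Omega'\ot1_b).
\]
By \eqref{same}, this prescription preserves all products $\alpha^*\alpha'$ of the morphisms involved. The ranges of the morphisms to which $Y_0$ is applied span $F$. So it defines an isometry $Y_0\colon F\to FF$.

By construction $Y_0$ satisfies the required relations when $a'=b'=\one$, and by (N1) it satisfies them in general. Since $\N_L$ and $\N_R^s$ are closed under adjoints, $Y_0Y_0^*$ is a non-zero projection in $\T(0,s)$. By Lemma \ref{Tlem} there is an isometry $V\in\T(0,s)$ with $VV^*=Y_0Y_0^*$. Take $Y=V^*Y_0$.
\end{proof}

\section{The Observables and their Sectors}

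A double cone is a set $O=(W_R+x)\cap(W_L+x')$ with $x'-x\in W_R$. Its {\em width} is the proper length of $x'-x$. We define
\begin{equation}\label{net}
\A(O)=U(x)N_R^0U(x)^*\ \cap\ U(x')N_L^0U(x')^*\ \subset\ \End F .
\end{equation}
For an unbounded region $W$, let $\A(W)$ be the $C^*$-algebra generated by the $\A(O)$ with $O\subset W$. Let $\A$ be the $C^*$-algebra generated by all of them. A prime on a region denotes its spacelike complement. Write $\pi_a$ for the representation of $\A$ on $\Hil_a=\Hom(\one,aF)$. The vacuum representation is $\pi_\one$.

Call a representation $\pi$ of $\A$ {\em admissible} if $\pi|_{\A(W)}$ is unitarily equivalent to $\pi_\one|_{\A(W)}$ for every left or right wedge $W$. This is the two-dimensional form of the selection criterion of \cite{BF}. It holds in particular if $\pi$ satisfies the Doplicher--Haag--Roberts criterion for all translates of some double cone.

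Given wedge duality, admissible representations are composed in the usual way \cite{F}. Up to equivalence, $\pi$ acts on $\Hil_\one$ and coincides with $\pi_\one$ on $\A(W_R)$. It then extends normally to an endomorphism of the von Neumann algebra of each left wedge containing $W_L$. Intertwiners lie in the algebra of $W_L$, and the tensor product is the composition of endomorphisms. We denote by $\mathrm{Sect}\,\A$ the resulting $C^*$-tensor category of finite direct sums of irreducible admissible representations.

\begin{thm}\label{main}
Let $\C$ be a finitely generated unitary tensor category. The net \eqref{net} is isotonous, local and Poincar\'e covariant, and has the following properties.
\begin{itemize}
\item[\rm(i)] The $\pi_q$, $q\in I$, are irreducible, mutually inequivalent, and covariant with positive energy. In $\bigoplus_q\Hil_q$ the vector $\Omega$ is invariant, and the energy is at least $1$ on its orthogonal complement.
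\item[\rm(ii)] $\pi_\one(\A(W))'=\pi_\one(\A(W'))''$ for every wedge $W$, and the modular groups of the wedges are the boosts.
\item[\rm(iii)] If $O$ has width greater than $s_0$, then $\A(O)$ is a type III factor, $\A(O)\Omega$ is dense in $\Hil_\one$, and $\pi_q|_{\A(O')}\cong\pi_\one|_{\A(O')}$ for all $q\in I$.
\item[\rm(iv)] The admissible representations are exactly the non-zero countable direct sums of the $\pi_q$.
\item[\rm(v)] The assignment $a\mapsto\pi_a$ extends to a unitary tensor equivalence $\C\simeq\mathrm{Sect}\,\A$. For $q\in I$ the subfactor $\pi_q(\A(W_L))''\subset\pi_q(\A(W_R))'$ is irreducible of index $d_q^2$.
\end{itemize}
\end{thm}

\begin{proof}
Isotony, locality and covariance follow from Sect.\,3. Put $\A(u,v)=N_R^u\cap N_L^v$. Fix $s>s_0$ and $Y$ as in Theorem \ref{split}. By (N2), for $u\le0$ and $v\ge s$,
\begin{equation}\label{ident}
Y\A(u,v)Y^*=\T(u,v),\qquad YN_L^vY^*=\T(-\infty,v),\qquad YN_R^uY^*=\T(u,\infty).
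\end{equation}
An infinite argument means that the corresponding commutation condition is dropped.

\medskip\noindent
(i) and (ii). We first show that the $\T(u,v)$, $u\le0$, generate $\T(-\infty,v)$. Decomposing the first factor of $FF$ into simple objects, we see that $\T(-\infty,v)$ is the $\sigma$-weakly closed span of the elements
\[
(\alpha'\ot1)\,w\,(\alpha^*\ot1),\qquad\alpha\colon a\to F,\quad\alpha'\colon a'\to F,\quad w\in\N_L^v(a,a').
\]
By (N1), such an element equals $(x\ot1)(1\ot w_1)$ with $w_1\in\N_L^v(\one,\bar aa')$ and $x\in\Hom(F\bar aa',F)$. By (N5), $x$ is a $\sigma$-weak limit of elements of $\bigcup_u\N_R^u(\bar aa',\one)$. So the element is a limit of transporters, as required.

By \eqref{ident} and covariance, $\A(W_L)$ is $\sigma$-weakly dense in $N_L^0$. In the same way $\A(W_R)$ is dense in $N_R^0$. By (N5), $\A$ is then dense in $\End F=\bigoplus_qB(\Hil_q)$. All $\Hil_q$ are non-zero, so (i) follows. Reducing Proposition \ref{BWprop} by the projections $p_\one\in M_L$ and $p'_\one\in M_R$ gives (ii).

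\medskip\noindent
(iii). By covariance we may assume $\A(O)=\A(0,s)$. This is a type III factor by \eqref{ident} and Lemma \ref{Tlem}. Conjugation by $Y$ identifies the weak closure of $\A(O')$ with $N_L^0\,\bar\ot\,N_R^s$, which is also a type III factor. So all its non-zero normal representations on separable spaces are equivalent. In particular every $\pi_q$ is admissible.

Choose unitaries $y_c\in\N_R^0(c,\one)$ and $w_c\in\N_L^s(\one,c)$. For $u\le0$ and $v\ge s$, the transporter \eqref{transp} factorizes as
\[
(yy_c^*\ot1)\cdot(y_c\ot1)(1\ot w_c)\cdot(1\ot w_c^*w).
\]
The first two factors lie in $\T(u,s)$ and the third in $\T(0,v)$. By Lemma \ref{Tlem},
\[
\A(u,v)=\A(u,s)\vee\A(0,v).
\]
Since $s>s_0$ is arbitrary, the net is additive for intervals overlapping by more than $s_0$. Hence the translates of $\A(0,s')$ generate $\End F$ whenever $s_0<s'<s$. Together with the spectrum condition, this gives the cyclicity of $\Omega$ by the Reeh--Schlieder argument.

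\medskip\noindent
(iv). The wedge algebras are type III factors, so non-zero countable direct sums of the $\pi_q$ are admissible. Conversely let $\pi$ be admissible, and transport it to $FF$ by $Y$. It has compatible normal extensions $\pi_-$ to the algebras $\T(-\infty,v)$, and a normal extension $\pi_+$ to $\T(0,\infty)$.

The projection $p=\Omega\Omega^*\ot1$ belongs to every $\T(-\infty,v)$. For $z\in\End(FF)$ put $\hat z=(\Omega^*\ot1)z(\Omega\ot1)$, so that $pzp=p(1\ot\hat z)$. We always have $1\ot\hat z\in\T(0,\infty)$. If $z\in\T(u,v)$, then $1\ot\hat z$ lies in the local algebra $\T(0,v)$. So for local $z$ and $\xi$ in the range of $\pi_-(p)$,
\[
\langle\xi,\pi(z)\xi\rangle=\langle\xi,\pi_+(1\ot\hat z)\xi\rangle .
\]
The right hand side is a normal functional of $z\in\End(FF)$.

Since $\T(-\infty,v)$ is a factor generated by local algebras, the range of $\pi_-(p)$ is a cyclic subspace for $\pi$. Therefore $\pi$ extends to a normal representation of $\End F=\bigoplus_qB(\Hil_q)$. This proves (iv).

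\medskip\noindent
(v). By (N3), choose unitaries $w_a\in\N_L(a,\one)$ for the non-zero objects $a$, with $w_\one=1$. Put
\[
\rho_a(z)=w_a(1_a\ot z)w_a^*,\qquad z\in\End F .
\]
By (N1) and (N2), $\rho_a$ maps $N_L^v$ into itself for $v\ge0$ and is the identity on $N_R^0$. Moreover $w_a$ implements an equivalence $\pi_a\cong\pi_\one\circ\rho_a$. So $\rho_a$ is the endomorphism attached to $\pi_a$.

Send $t\in\Hom(a,b)$ to $w_b(t\ot1)w_a^*$. This is a $*$-functor. It is fully faithful by (i) and essentially surjective by (iv). The unitaries
\[
\mu_{a,b}=w_{ab}(1_a\ot w_b^*)w_a^*\in N_L^0
\]
intertwine $\rho_a\rho_b$ with $\rho_{ab}$ and are natural in $a$ and $b$. They satisfy
\[
\mu_{ab,c}\,\mu_{a,b}=w_{abc}(1_{ab}\ot w_c^*)(1_a\ot w_b^*)w_a^*=\mu_{a,bc}\,\rho_a(\mu_{b,c}).
\]
So the functor is a unitary tensor equivalence.

By (ii), the subfactor in (v) is isomorphic to $\rho_q(N_L^0)\subset N_L^0$. The images of $r_q$ and $\bar r_q$ solve the conjugate equations for $\rho_q$. So the index is finite and the relative commutant is finite dimensional. That commutant is isomorphic to the algebra of those $w\in\N_L(q,q)$ which commute with $1_q\ot N_L^0$. This algebra is invariant under boosts, so the vectors $w\Omega_q$ form a finite dimensional boost invariant space. As $B$ has no eigenvectors containing particles, $w\Omega_q$ is a multiple of $\Omega_q$, and $w$ is a scalar. For an irreducible endomorphism the index is $\|r_q\|^2\|\bar r_q\|^2=d_q^2$ \cite{Lo}.
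\end{proof}

\section{Examples with Non-Integral Dimensions}

Let $\C$ be a fusion category. The space $\Hil$ of Sect.\,3 decomposes under $\A$ as
\[
\Hil=\bigoplus_{q\in I}V_q\ot\Hil_q,\qquad V_q=\bigoplus_{a,b\in I}\Hom(\one,a\bar qb),\qquad\dim V_q=\sum_{a,b}N_{aq}^b .
\]
By Theorem \ref{main}(i), the commutant of the observables on $\Hil$ is $\bigoplus_q\End V_q$. This is the $C^*$-algebra underlying the weak Hopf algebra attached to $\C$ in \cite[Sect.\,4]{BSz}. It thus appears in the same position as a global gauge group does in four dimensions. More generally, the representation category of every pure finite dimensional weak $C^*$-Hopf algebra is a unitary fusion category, so it is $\mathrm{Sect}\,\A$ for one of our nets.

For the Lee--Yang fusion rule $\tau\tau\cong\one\oplus\tau$, with its unitary $6j$-symbols, one can take $X=\one\oplus\tau$. The theory has exactly two sectors, of dimensions $1$ and $(1+\sqrt5)/2$. The commutant of the observables is $M_2\oplus M_3$, the algebra of \cite[Sect.\,5]{BSz}. The construction applies equally to the fusion categories of the Haagerup, Asaeda--Haagerup and extended Haagerup subfactors.

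Among infinite categories, we may take the representations of any compact matrix quantum group. We may also take the Temperley--Lieb--Jones category with any loop parameter at least $2$. Including the finite Temperley--Lieb--Jones categories, we see that every number in
\[
\{2\cos(\pi/n):n\ge3\}\cup[2,\infty)
\]
is the dimension of an irreducible positive energy sector of a massive relativistic theory. By Jones's index theorem no other finite value is possible.

\section*{Appendix: Modular Nuclearity of the Sigma Models}

Let $\C$ be the category of finite dimensional Hilbert spaces and $X=\mathbb C^N$. Then (A.1--4) describe a regular factorizing $S$-matrix for $N$ species of particles of equal mass, not necessarily diagonal. By \eqref{damp} and Theorem \ref{est}, the map
\[
M_R\ni y\longmapsto\Delta_{M_R}^{1/4}U(s)y\Omega=e^{-sH}e^{\pi B/2}y\Omega
\]
has nuclear norm at most $\sum_{n\ge0}(CNe^{2-s})^n$, which is finite for $s>s_0$. So the modular nuclearity condition holds at large distances, without the intertwiner conjecture of \cite{AL} and without any assumption on $S(0)$. The $S$-matrices of the $O(N)$ sigma models, $N\ge3$, satisfy (A.1--4) \cite{AL}. By Theorem \ref{main}(iii), these models therefore have local observable algebras with a cyclic vacuum in all sufficiently large double cones.

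\end{document}
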